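# The mapping class group of an elliptic fibration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi:M\to S^2$ be an elliptic fibration with $12d$ nodal fibers. We prove that its smooth fiber-preserving mapping class group is the semidirect product of the smooth Mordell–Weil group and the fundamental group of the moduli space of nodal Weierstrass fibrations. In particular, this group is finitely presented, and every liftable braid is the monodromy of an algebraic family. The latter statement answers a question of Lönne from 2004. We also deduce that a fiber-preserving diffeomorphism of a K3 surface that acts trivially on homology is smoothly isotopic to the identity.

## 1. Introduction

Let $\pi:M\to S^2$ be a genus one Lefschetz fibration with critical values $D\neq\emptyset$, all of whose singular fibers have type $I_1$. Consider the diffeomorphisms of $M$ that take fibers to fibers and preserve the orientations of base and fiber. Let $\mathrm{Mod}(\pi)$ be their group of components. The fiberwise translations give a subgroup, the *smooth Mordell–Weil group* $\mathrm{MW}(\pi)$. The action on the base gives a quotient, the group of *liftable braids* $\mathrm{Br}(\pi)\subset\mathrm{Mod}(S^2,D)$.

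Let $U_k$ be the space of pairs $(A,B)$ of binary forms of degrees $2k$ and $3k$ such that $A^3-B^2$ has $6k$ distinct roots. By the Moishezon–Livné theorem [Moi], $|D|=12d$ and $\pi$ is smoothly isomorphic to the Weierstrass fibration
$$y^2=x^3-3Ax+2B$$
of any $(A,B)\in U_{2d}$. We take $\pi$ to be of this form. The moduli stack of these fibrations is
$$\mathcal M_d=[U_{2d}/G_d],\qquad G_d=\mathrm{Aut}(\mathbb P^1,\mathcal O(d))=\mathrm{GL}_2(\mathbb C)/\mu_d .$$
It has dimension $10d-2$, whereas the critical values of a smooth fibration move freely in $12d-3$ complex dimensions.

### Previous results

Farb and Looijenga [FL1] proved that $\mathrm{MW}(\pi)\cong e^\perp/\mathbb Ze\cong\mathbb Z^{12d-4}$, where $e\in H_2(M)$ is the fiber class. The isomorphism is $\tau\mapsto\tau_*\sigma-\sigma$, where $\sigma$ is the class of the zero section. Morariu [Mo1, Mo2] extended this computation to arbitrary Kodaira fibers.

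Much less was known about the rest of $\mathrm{Mod}(\pi)$. Lönne [L1] computed the group of braids that arise from algebraic families of fibrations with $6k$ fibers of type $I_1$ and $l$ of type $I_0^*$. He asked whether diffeomorphisms give any further braids, and showed that they do not when $k\le1$ [L1, L2]. This covers no fibration over $S^2$ with only nodal fibers.

Jackson proved that $\mathrm{Br}(\pi)$ has infinite index [J1] and trivial normal core [J2] in $\mathrm{Mod}(S^2,D)$. Farb and Looijenga [FL2] used moduli spaces of genus one fibered K3 surfaces to study mapping class groups, and the idea of comparing their fundamental groups with $\mathrm{Mod}(\pi)$ is theirs. To my knowledge, finite generation of $\mathrm{Mod}(\pi)$ was not known for any $d$.

### New results

**Theorem A.** *For every $d\ge1$, the monodromy homomorphism $\pi_1^{\rm orb}(\mathcal M_d)\to\mathrm{Mod}(\pi)$ is injective, and*
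$$\mathrm{Mod}(\pi)=\mathrm{MW}(\pi)\rtimes\pi_1^{\rm orb}(\mathcal M_d).$$
*The group $\mathrm{Br}(\pi)$ is the quotient of $\pi_1^{\rm orb}(\mathcal M_d)$ by the fiberwise involution.*

**Corollary B (Lönne's question).** *Consider an elliptic fibration over $\mathbb P^1$ whose singular fibers are $6k$ of type $I_1$ and $l$ of type $I_0^*$, with $k\geq1$ and $l\ge0$. Every liftable braid is the monodromy of an algebraic family of such fibrations.*

**Corollary C.** *The groups $\mathrm{Mod}(\pi)$ and $\mathrm{Br}(\pi)$ are finitely presented. For a suitable system of Artin generators $\sigma_i$, the group $\mathrm{Br}(\pi)$ is generated by*
$$\sigma_1^3\quad\text{and}\quad\sigma_{i+1}\sigma_i\sigma_{i+1}^{-1}\quad(1\le i\le 12d-2).$$
*Its abelianization is $\mathbb Z\oplus\mathbb Z/12$.*

**Corollary D.** *Let $d=2$, so that $M$ is a K3 surface. A fiber-preserving diffeomorphism that acts trivially on $H_2(M;\mathbb Z)$ is smoothly isotopic to the identity.*

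The smooth Torelli group of the K3 surface is conjectured to be trivial. Corollary D proves the fiber-preserving case only.

An embedded arc joining two points of $D$, and otherwise avoiding $D$, is *matching* if the two vanishing cycles agree along it. Donaldson [Do] asked, for polynomials, which arcs are contracted by algebraic degenerations. Lönne [L2] settled this for triple covers of the line with four or six branch points.

**Corollary E.** *Every matching arc of $\pi$ is contracted along some path in $U_{2d}$ that starts at $\pi$ and tends to a fibration with one fiber of type $I_2$.*

### Method

We record a fibration by the level set $\operatorname{Re}J=\frac12$ of its $j$-invariant. For a holomorphic fibration, every component of this set passes through a critical value of $\pi$. For a smooth one there may also be closed circles. The main step removes these circles coherently in families.

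Related pictures appear in work on dessins [De] and charts [KMMW]. The use of generic two-parameter families of functions follows Cerf and Hatcher–Thurston [HT].

## 2. The marked moduli space

Let $\Gamma=\mathrm{PSL}_2(\mathbb Z)$ act on the upper half-plane $\mathbb H$. Normalize $j:\mathbb H\to\mathbb C$ so that the points with stabilizers of order $3$ and $2$ go to $0$ and $1$.

A point of $U_k$ gives the rational function $J=A^3/(A^3-B^2)$. These are exactly the functions of degree $6k$ with simple poles, whose zeros have order divisible by $3$, and for which $J-1$ has zeros of even order. The function $J$ determines $(A,B)$ up to $(\lambda^2A,\lambda^3B)$. The germs of holomorphic maps $\tau$ to $\mathbb H$ with $j\circ\tau=J$ form a principal $\Gamma$-bundle over the complement of the poles.

Fix a point of $U_k$. Write $S$ for its base, viewed as a smooth oriented sphere. Write $D$ for the set of poles, called *marked points*, and $\hat S\to S\setminus D$ for the $\Gamma$-bundle. Isotopies of $S$ fix $D$ and are lifted to $\hat S$.

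A *marking* of $J$ is an isotopy class of oriented diffeomorphisms $(S,D)\to(\mathbb P^1,J^{-1}(\infty))$ together with a lift to the $\Gamma$-bundles. Let $\mathcal A$ be the complex manifold of marked functions $J$ modulo $\mathrm{PGL}_2(\mathbb C)$.

**Theorem 2.1.** *For every $k\ge1$, the space $\mathcal A$ is connected and simply connected.*

For an equivariant map $f:\hat S\to\mathbb H$, write $J_f$ for the function on $S\setminus D$ induced by $j\circ f$. By uniformization, a point of $\mathcal A$ is an isotopy class of maps $f$ for which $J_f$ is an oriented branched covering $S\to\mathbb P^1$ with simple poles. As usual for Hurwitz spaces, nearby points are obtained by modifying the covering near its critical points. In particular, the values at simple critical points outside $J^{-1}\{0,1\}$ can be moved independently.

Let $X$ be the space of all smooth equivariant maps $f:\hat S\to\mathbb H$ such that $1/J_f$ extends by $0$ to an oriented local diffeomorphism at each marked point.

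The space $X$ is weakly contractible. Indeed, the germ of $f$ at a marked point amounts to a germ of an oriented coordinate with a branch of its logarithm. Such germs form a space equivalent to the universal cover of $\mathrm{GL}_2^+(\mathbb R)$. Away from $D$, the map $f$ is an arbitrary section of a bundle with contractible fiber $\mathbb H$.

## 3. Patterns

### Definitions

The set $\{\operatorname{Re}j=\frac12\}\subset\mathbb H$ is a disjoint union of *lines*, permuted simply transitively by $\Gamma$. Call the complementary components *tiles*. A tile is *black* if $\operatorname{Re}j<\frac12$ on it, and *white* otherwise. It has $q$ sides, which its stabilizer $\mathbb Z/q$ permutes cyclically. Here $q=3$ for black tiles and $q=2$ for white tiles.

If $f\in X$ is transverse to the lines, then $D\cup\{\operatorname{Re}J_f=\frac12\}$ is a closed $1$-manifold, whose lifted pieces are labeled by $f$. We abstract this situation.

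A *pattern* is a closed $1$-submanifold $P\subset S$ containing $D$, with a labeling. Its *edges* are the components of $P\setminus D$, and its *regions* are the components of $S\setminus P$. The labeling equivariantly assigns a line to each lift of an edge to $\hat S$, and a tile to each lift of a region. The two sides of a lifted edge must carry the two tiles adjacent to its line. Near $D$, the pattern must agree with that of some $f\in X$.

A component of $P$ is a *polygon* if it meets $D$, and a *circle* otherwise. A circle is *trivial* if it bounds a disc in $S\setminus D$, and *essential* otherwise. The *level* $\ell(P)$ is the number of essential circles.

A pattern is *reduced* if it has no trivial circles. The *reduction* of $P$ is obtained by erasing its trivial circles and extending the outside labels over their discs.

We use two basic facts.

**(P1)** Follow the boundary of a lifted region. At each marked point, the edge label advances to the next side of the region's tile. So a boundary component with $n_i$ marked points has monodromy $n_i\in\mathbb Z/q$. Since regions are planar, $\sum n_i\equiv0\pmod q$.

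**(P2)** If $P$ is reduced, a diffeomorphism that preserves $P$ and is isotopic to the identity is isotopic to the identity through diffeomorphisms preserving $P$.

For (P2), note that by (P1) no region is a disc with one marked point on its boundary. The edges of $P$ are therefore essential arcs and curves in $S\setminus D$. The claim follows from the contractibility of the space of such systems in a given isotopy class [Gr].

### Surgery

Let $\alpha$ be an embedded arc crossing a region, with its two *feet* on edges. It is *admissible* if the two feet of a lift have the same label. Band surgery along an admissible arc gives a pattern $P_\alpha$, in which the band takes the tile on the other side of that line. Surgery along the dual arc recovers $P$. During isotopies of arcs, feet may slide along edges but not across marked points.

An admissible arc is a *merge* if it joins different components of $P$. Otherwise it splits a component in two, and its dual is a merge.

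**(P3)** A merge with a foot on a trivial circle does not change the isotopy class of the reduction. A merge of two polygons does not change the circles. Every other merge lowers the level.

**(P4)** Given disjoint admissible arcs, a merge that is alone in its region remains a merge after surgery along any of the others.

For (P4), observe that the two feet lie in different complementary discs of the region. Each of the other surgeries takes place within one such disc.

Two disjoint admissible arcs give a *square* $(P;\alpha,\beta)$, with corners $P,P_\alpha,P_\beta,P_{\alpha\beta}$. Three give a *cube*.

### Systems

*Transport data of level $m$* consist of:

- a set $L(P)$ for each isotopy class of reduced patterns with $\ell(P)\le m$;
- a bijection $t_\alpha:L(P)\to L(P_\alpha)$ for each isotopy class of pairs consisting of such a $P$ and a merge $\alpha$.

Here $L$ of an arbitrary pattern means $L$ of its reduction. By (P2), the pairs $(P,\alpha)$ with $P$ fixed correspond to isotopy classes of merges in the regions of $P$.

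These data assign a bijection to every surgery between patterns of level at most $m$. A merge with a foot on a trivial circle gets the identity. Any other merge is also a merge of the reduction. A split gets the inverse of the bijection of its dual merge.

The data form a *system* if every square whose corners have level at most $m$ commutes. We allow $m=\infty$.

**Lemma 3.1.** *It suffices to check commutativity for squares $(P;\alpha,\beta)$ in which $P$ is reduced, both arcs are merges, and $P$ has the largest level among the corners.*

*Proof.* Base the square at a corner with the most components. Then both arcs are merges.

Suppose they join different pairs of components. Each remains a merge after surgery along the other, so $P$ has the largest level. If the arcs meet no trivial circle, pass to the reduction.

Otherwise, let $b$ be innermost among the trivial circles they meet. Both arcs lie outside its disc. If only one arc meets $b$, two opposite sides of the square are identities and the other two agree. If both meet $b$, the two sides at $P$ are identities. The other two are both the merge along the arc obtained by joining $\alpha$ to $\beta$ across the disc. In either case the square commutes.

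Now suppose the arcs join the same pair. Then the dual arcs at $P_{\alpha\beta}$ are also merges of a single pair. At either of these two corners, if the pair includes a trivial circle, then both adjacent sides are identities and preserve the level. If this happens at both corners, the square commutes. Otherwise the largest level is attained at one of these two corners where it does not happen. Base the square there and reduce. ∎

**Lemma 3.2.** *Fix a system of level $m$. Let $\alpha,\beta$ be disjoint merges in different regions of $P$, with $\ell(P_\alpha),\ell(P_\beta)\le m$. Then the composite*
$$L(P_\alpha)\to L(P_{\alpha\beta})\to L(P_\beta)$$
*depends only on the individual isotopy classes of $\alpha$ and $\beta$, even if $\ell(P)>m$.*

*Proof.* We must show that nothing changes when a foot of $\beta$ passes a foot of $\alpha$ on the other side of an edge. Call the new arc $\beta'$.

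In a disc containing the arcs, $P$ consists of three parallel strands with the same label. Number their endpoints cyclically. Up to exchanging $\beta$ and $\beta'$, the five patterns are the matchings
$$P=16|25|34,\qquad P_{\alpha\beta}=14|23|56,\qquad P_{\alpha\beta'}=12|36|45,$$
$$P_\alpha=12|34|56,\qquad P_\beta=16|23|45.$$
Rotation of the disc by $2\pi/3$ permutes the first three and fixes the last two. Hence $P_\alpha,P_{\alpha\beta},P_\beta,P_{\alpha\beta'}$ also form a square. Its corners have level at most $m$ by (P3) and (P4), so it commutes. ∎

Along a generic path in $X$, the pattern changes by isotopies, surgeries, and births and deaths of trivial circles. Assign the identity to births and deaths. A system of level $\infty$ then assigns a bijection to each generic path.

**Lemma 3.3.** *The bijection assigned to a generic loop in $X$ is the identity.*

*Proof.* Fill the loop by a generic disc. Since $j$ is a local diffeomorphism along the lines, ordinary jet transversality applies to the function $\operatorname{Re}J_f$ at the level $\frac12$.

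That level is singular along finitely many curves in the parameter disc. Outside finitely many points, it contains just one Morse critical point. At each remaining point it contains either two Morse points or one cusp $x^3\pm y^2$.

A small loop around a point with two saddles traverses a square. If one of the two points is an extremum, its small circle does not affect the bijection for the other event. Around a cusp, a trivial circle is born and then merged, and both bijections are identities. ∎

## 4. Removing the circles

**Proposition 4.1.** *Every system of level $0$ extends to a system of level $\infty$.*

Let $P$ be reduced of level $m\ge1$. Its circles cut the sphere into pieces. At least two of these are discs, which we call the *ends* of $P$.

Let $E$ be an end with boundary circle $c$, and let $R_E\subset E$ be the region adjacent to $c$. The other boundary components of $R_E$ are polygons, and there is at least one. An *exit* from $E$ is a merge in $R_E$ from $c$ to a polygon. Exits lower the level.

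Call two exits $\alpha,\alpha'$ from $E$ *adjacent* if they are disjoint and $\ell(P_{\alpha\alpha'})<m$.

**Lemma 4.2.** *The isotopy classes of exits from $E$ form a nonempty connected graph under adjacency. Any merge of two polygons is disjoint from some exit from $E$.*

*Proof.* By (P1), any arc in $R_E$ from $c$ to a polygon becomes admissible after its foot is moved past a suitable number of marked points. So exits exist.

Let $\beta$ merge two polygons. If $\beta$ is not in $R_E$, any exit can be made disjoint from it. If $\beta$ is in $R_E$, take an exit of $P_\beta$ and slide its foot off the band.

For connectivity, let $s$ be the number of polygons bounding $R_E$.

If $s=1$, then $R_E$ is an annulus, and an exit is determined by the polygon edge on which it ends. Two different exits can be made disjoint. Surgery along both gives two components that each contain a marked point, so the exits are adjacent.

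If $s\ge2$, collapse the polygons to punctures. Consider the graph of arcs from $c$ to a puncture, in which disjoint arcs to different punctures are joined. The braid group acts transitively on its vertices. Each standard generator either fixes the standard arc to the first puncture or takes it to a neighbor. So this graph is connected, and it has no isolated vertex.

Every vertex of this graph is represented by an exit. Any two exits representing neighboring vertices can be made disjoint, because the necessary twisting takes place in collars of different polygons. They are then adjacent by (P3). This proves connectivity. ∎

*Proof of Proposition 4.1.* We extend a system of level $m-1$ to level $m$. Call a square *low* if all its corners have level less than $m$. Low squares commute by hypothesis. We repeatedly use the fact that if five faces of a cube commute, so does the sixth.

Each step below is carried out for all reduced $P$ of level $m$.

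**Step 1: the set $L(P)$ and the maps for exits.** Let $\alpha,\gamma$ be disjoint exits that are either adjacent or from different ends. Define $\theta_{\gamma\alpha}$ to be the composite
$$L(P_\alpha)\to L(P_{\alpha\gamma})\to L(P_\gamma).$$
For different ends, it depends only on the two isotopy classes, by Lemma 3.2.

Suppose $\alpha,\alpha',\gamma$ are exits from three different ends, or that $\alpha,\alpha'$ are adjacent and $\gamma$ is from another end. By (P3) and (P4), the three faces of the cube $(P;\alpha,\alpha',\gamma)$ that do not contain $P$ are low. Therefore
$$\theta_{\alpha'\alpha}=\theta_{\alpha'\gamma}\,\theta_{\gamma\alpha}.\tag{1}$$

For adjacent $\alpha,\alpha'$, the right side is thus independent of $\gamma$. By Lemma 4.2, it is independent of $\gamma$ for any two exits $\alpha,\alpha'$ from the same end. Use it to define $\theta_{\alpha'\alpha}$ for all such pairs. Then (1) holds for all triples of exits.

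The maps $\theta$ therefore identify all the sets $L(P_\alpha)$ with a single set. Call it $L(P)$, and let $t_\alpha:L(P)\to L(P_\alpha)$ be the identifications. Squares formed by adjacent exits, or by exits from different ends, commute by construction.

**Step 2: the other merges.** Let $\beta$ be a merge that is not an exit. Choose an exit $\alpha$ from an end not containing $\beta$.

Three sides of the square $(P;\alpha,\beta)$ already have bijections. Indeed, either $\ell(P_\beta)<m$, or $\beta$ joins two polygons and $\alpha$ is an exit of $P_\beta$. Define $t_\beta$ so that the square commutes.

This definition is invariant under isotopies of $\alpha$ and $\beta$. If $\ell(P_\beta)<m$, this is Lemma 3.2. Otherwise the two arcs meet no common component.

Now replace $\alpha$ by an adjacent exit $\alpha'$, or by an exit $\alpha'$ from another end not containing $\beta$. Consider the cube $(P;\alpha,\alpha',\beta)$.

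- The faces $(P_\alpha;\alpha',\beta)$ and $(P_{\alpha'};\alpha,\beta)$ are low.
- The faces $(P;\alpha,\alpha')$ and $(P_\beta;\alpha,\alpha')$ are low or commute by Step 1.

So $\alpha$ and $\alpha'$ define the same $t_\beta$. By Lemma 4.2, $t_\beta$ is well defined. Together with Step 1, we obtain:

> $(\ast)$ The square $(P;\alpha,\beta)$ commutes whenever $\beta$ is a merge and $\alpha$ is an exit from an end not containing $\beta$.

**Step 3: all squares commute.** By Lemma 3.1, it suffices to treat $(P;\beta,\beta')$ with $P$ reduced of level $m$ and $\beta,\beta'$ merges. In each case we add an exit $\alpha$ and check the other five faces of the cube $(P;\alpha,\beta,\beta')$.

*Case (a): the arcs join different pairs, and some end contains neither.* Take $\alpha$ from that end. The face $(P_\alpha;\beta,\beta')$ is low. Each of the four side faces is low or commutes by $(\ast)$.

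*Case (b): the arcs join different pairs, and every end contains one of them.* Then there are exactly two ends, $E\supset\beta$ and $E'\supset\beta'$. If either arc is an exit, apply $(\ast)$.

Otherwise both arcs join polygons. By Lemma 4.2, choose an exit $\alpha$ from $E$ disjoint from $\beta$. The face $(P_\alpha;\beta,\beta')$ is low. The two faces spanned by $\alpha,\beta'$ commute by $(\ast)$. The two spanned by $\alpha,\beta$ commute by Case (a), using $E'$.

By the proof of Lemma 3.1, we have now treated every square of level at most $m$ formed by merges of different pairs.

*Case (c): the arcs join the same pair.* They then lie in one region, since each component of $P$ separates $S$. Take an exit $\alpha$ from an end $E$ not containing that region, and put $c=\partial E$.

By (P4), $\alpha$ is a merge at all four corners of the square. So the four side faces are of the kind already treated. It remains to make $(P_\alpha;\beta,\beta')$ low. Note that $\beta$ and $\beta'$ do not touch the polygon on which $\alpha$ ends.

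If $c$ is not in the pair, then $\alpha$ lowers the level at every corner. If $c$ is in the pair, then $P_\beta$ and $P_{\beta'}$ already have level less than $m$. Should $P_{\beta\beta'}$ have level $m$, one of its two new components is an essential circle, and that circle contains a subarc of $c$. Slide the foot of $\alpha$ along $c$ onto this subarc. Then $\alpha$ lowers the level at that corner too. ∎

## 5. Proof of Theorem 2.1

### A single region

Let $R$ be a compact connected planar surface, labeled like a region of a pattern, so that (P1) holds. Assume its $b$ boundary components carry $n_1,\dots,n_b\ge1$ marked points. Write $\sum n_i=qN$.

Identify the corresponding closed half of the $j$-sphere with the closed unit disc. Choose the identification to send the special value $0$ or $1$ to $0$, and $\infty$ to $1$. If $w$ is the coordinate on this disc, then $w^{1/q}$ is a coordinate on a tile.

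Let $\mathcal A(R)$ be the space of isotopy classes of equivariant, label-respecting maps to the tiles that induce an oriented branched covering $w$ from $R$ to the disc, with $w^{-1}(1)$ the set of marked points.

Call $R$ *exceptional* if $q=b=3$ and $n_1=n_2=n_3=1$.

**Lemma 5.1.** *The space $\mathcal A(R)$ is nonempty and connected. It is simply connected unless $R$ is exceptional.*

*Proof.* Cap the boundary components by discs, and extend $w$ over the $i$-th disc with a single pole, of order $n_i$. This gives a rational function whose finite critical values lie in the open unit disc.

Choose a marked point on each boundary component. The ray $w\in[1,\infty]$ starting there defines a tangent direction at the pole. Normalize the coordinate $z$ so that the first pole is at $\infty$, its direction is the positive real axis, and $w\sim z^{n_1}$. This fixes $z$ up to translation, which does not affect homotopy types. Then
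$$w=\frac{p(z)^q}{\prod_{i=2}^b(z-z_i)^{n_i}},\qquad p\text{ monic of degree }N,\quad p(z_i)\ne0.$$

The identification with $R$, up to isotopy, is a point of the universal cover of the space of configurations $(z_2,\dots,z_b)$ with tangent directions. Write it as $(\tilde z,\vartheta_2,\dots,\vartheta_b)$. Here $\tilde z$ lies in the contractible universal cover of the ordered configuration space, and $\vartheta_i\in\mathbb R$.

The condition that $w$ be positive in the direction $\vartheta_i$ reads
$$q\arg p(z_i)\equiv n_i\vartheta_i+\sum_{h\ne 1,i}n_h\arg(z_i-z_h)\pmod{2\pi}.$$
By (P1), $w^{1/q}$ has the required monodromy on $R$. The labels impose one further condition for each $i\ge 2$: continuation of $w^{1/q}$ along a fixed path from the first boundary component to the $i$-th must reach the prescribed side of the tile. This selects one of the $q$ solutions above. The conditions therefore take the form
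$$\arg p(z_i)\equiv \frac{n_i}{q}\vartheta_i+\psi_i(\tilde z)\pmod{2\pi},$$
with $\psi_i$ continuous and real valued. Since $n_i\neq0$, choosing $\vartheta_i$ is the same as choosing a logarithm of $p(z_i)$.

We may drop the bound on the critical values without changing the weak homotopy type, since $w(z)\mapsto s^{n_1}w(z/s)$ multiplies them by $s^{n_1}$. So $\mathcal A(R)$ is weakly equivalent to the space of tuples
$$(\tilde z,\ p,\ \log p(z_2),\dots,\log p(z_b)).$$

By the Vandermonde determinant, the hyperplanes $p(z_i)=0$ and the hyperplane at infinity are in general position in $\mathbb P^N$. Our space is therefore a fiber bundle over a contractible base. Its fiber is the universal abelian cover of the complement of these $b$ hyperplanes, which is nonempty and connected.

The complement has abelian fundamental group if $N\ge2$, by Zariski's theorem on normal crossing arrangements (see [Ha]). This also holds if $N=1$ and $b\le2$. If $N=1$, then $b\le\sum n_i=q$, so only the exceptional case remains. ∎

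### Chambers and walls

At a point of $\mathcal A$, orient the graph $\{\operatorname{Re}J=\frac12\}$ with black on the left. Then $\operatorname{Im}J$ increases along it. So a nonsingular level set has no circles.

For a pattern $P$ without circles, let $\mathcal A_P\subset\mathcal A$ be the open *chamber* where the pattern is isotopic to $P$. The *walls* are the hypersurfaces where the level set contains exactly one critical point, and this point is simple. The complement of the chambers and walls has real codimension at least two.

Let $\Sigma$ be obtained from a pattern by collapsing $s\le2$ disjoint admissible arcs to four-valent vertices. Let $\mathcal A_\Sigma$ be the locus where the labeled level set is isotopic to $\Sigma$.

**Lemma 5.2.** *If none of the $2^s$ resolutions of $\Sigma$ has a circle, then $\mathcal A_\Sigma$ is nonempty and connected. For $s=0$ we have $\mathcal A_P\cong\prod_R\mathcal A(R)$, the product over the regions of $P$.*

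*Proof.* At a vertex, incoming and outgoing edges alternate. So an embedded oriented cycle of $\Sigma$ is a component of some resolution. Hence every oriented cycle meets $D$.

It follows that we can assign real heights to the vertices so that they increase along the edges joining vertices in $\Sigma\setminus D$. The set $H$ of such assignments is convex. It also follows that every boundary component of every piece $R$ of $S$ cut along $\Sigma$ carries a marked point.

Given heights and a point of each $\mathcal A(R)$, isotope the coverings near their boundaries so that they agree along $\Sigma$ and $\operatorname{Im}J$ takes the given heights at the vertices. They then glue to a branched covering of the sphere. This defines a continuous map
$$H\times\prod_R\mathcal A(R)\to\mathcal A_\Sigma,$$
which is surjective by cutting. Now apply Lemma 5.1.

For $s=0$, cutting is well defined on isotopy classes by (P2), and gives a continuous inverse. ∎

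In particular, each merge $\alpha$ of a pattern $P$ without circles determines a nonempty connected wall between $\mathcal A_P$ and $\mathcal A_{P_\alpha}$. Every wall arises in this way.

**Lemma 5.3.** *Every loop in a chamber is null-homotopic in $\mathcal A$.*

*Proof.* By Lemmas 5.1 and 5.2, it suffices to treat a loop in one exceptional factor $\mathcal A(R)$ of $\mathcal A_P$.

Let $a$ be a boundary polygon of $R$. It has one marked point. By (P1), the white region on its other side has another boundary polygon $a'$, and contains a merge $\alpha$ from $a$ to $a'$.

The region $R$ is still one of the pieces for the wall of $\alpha$. So the gluing map places our loop in that wall, with all other coordinates constant. Move the critical value slightly off the line $\operatorname{Re}j=\frac12$.

On one side we recover the given loop, up to free homotopy in $\mathcal A_P$. On the other side we obtain a loop in $\mathcal A_{P_\alpha}$ in which only one factor varies. That factor belongs to the region formed by joining $R$ to the black region beyond $a'$. This region has more than three marked points, so its factor is simply connected. ∎

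*Proof of Theorem 2.1.* Let $\mathcal L$ be a locally constant sheaf of sets on $\mathcal A$. For a reduced pattern $P$ of level $0$, let $L(P)$ be the set of sections of $\mathcal L$ over $\mathcal A_P$. By Lemmas 5.2 and 5.3, it is identified with every stalk over that chamber. Crossing the connected wall of a merge $\alpha$ defines a bijection $t_\alpha$.

We check that these data form a system of level $0$. Let $(P;\alpha,\beta)$ be as in Lemma 3.1.

If $P_{\alpha\beta}$ has a trivial circle, then $\alpha$ and $\beta$ join the same two polygons and cobound a rectangle without marked points. So $t_\alpha=t_\beta$, and the other two sides are identities.

Otherwise no corner has a circle. Lemma 5.2 then gives a point of $\mathcal A$ where both arcs are collapsed. Moving its two critical values independently gives a small contractible loop that crosses the four walls of the square. So the square commutes.

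By Proposition 4.1, the system extends to level $\infty$.

Choosing representatives of the markings lifts a generic loop in $\mathcal A$ to a generic path in $X$, which closes up by an isotopy. The monodromy of $\mathcal L$ along the original loop is the bijection assigned to this loop in $X$. It is the identity by Lemma 3.3. Since $\mathcal L$ was arbitrary, every component of $\mathcal A$ is simply connected.

Finally, $X$ is connected, so the extended system gives a bijection between the stalks of $\mathcal L$ over any two chambers. If $\mathcal A$ were disconnected, we could choose $\mathcal L$ with stalks of different cardinalities. Hence $\mathcal A$ is connected. ∎

## 6. Proof of Theorem A

Take $k=2d$. Let $V$ be the local system on $S\setminus D$ formed by the first homology groups of the fibers. Let $\mathrm{Aut}(V)$ be the group of isotopy classes of oriented diffeomorphisms of $(S,D)$ equipped with an orientation-preserving lift to $V$.

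The monodromy group of $V$ is $\mathrm{SL}_2(\mathbb Z)$. So the kernel of $\mathrm{Aut}(V)\to\mathrm{Mod}(S,D)$ is $\{\pm1\}$. Also, an isomorphism of the associated $\Gamma$-bundles lifts in exactly two ways to the local systems, because the local monodromies all have trace $2$.

Let $\tilde U\to U_{2d}$ be the principal $\mathrm{Aut}(V)$-bundle of fibrations marked by $(S,D,V)$. The group $G_d$ acts freely on $\tilde U$, and its element $-1$ exchanges the two lifts just mentioned. Thus $\tilde U/G_d=\mathcal A$ and
$$\mathcal M_d=[\mathcal A/\mathrm{Aut}(V)].$$
By Theorem 2.1, monodromy is an isomorphism
$$\pi_1^{\rm orb}(\mathcal M_d)\xrightarrow{\ \cong\ }\mathrm{Aut}(V).\tag{2}$$

Families of nodal Weierstrass fibrations are smoothly locally trivial as fibrations with section. This follows from the holomorphic Morse lemma with parameters near the nodes, and from lifting vector fields elsewhere. So (2) factors through $\mathrm{Mod}(\pi)$.

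The group $\mathrm{MW}(\pi)$ injects into $\mathrm{Mod}(\pi)$, since it acts faithfully on $H_2(M)$ [FL1]. Theorem A therefore follows from the next lemma.

**Lemma 6.1.** *Every element of the kernel of $\mathrm{Mod}(\pi)\to\mathrm{Aut}(V)$ is represented by a fiberwise translation.*

*Proof.* Let $F$ represent such an element, and let it cover $g$. Near a node choose coordinates with $\pi(x,y)=xy$. The rescalings $F(sv)/s$ cover $g(s^2z)/s^2$, and join the germ of $F$ to its derivative.

The derivative preserves $\{xy=0\}$. After possibly exchanging the axes, it has the form $(\varphi(x),\psi(y))$, with $\varphi,\psi$ real linear and $\varphi(x)\psi(y)=dg(xy)$. Then
$$\varphi/\varphi(1)=\psi/\psi(1)=dg/dg(1)$$
is an orientation-preserving real linear field automorphism of $\mathbb C$, hence the identity. Exchanging the axes would reverse the vanishing cycle, so it does not occur. Thus the germ of $F$ is joined to the identity through fiber-preserving germs.

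Such a path extends to a fiber-preserving isotopy of $M$. To see this, cut off the generating vector field on the base, and lift it by a partition of unity, keeping the given lift near the node. So we may assume that $F$ is the identity near the nodes.

Choose an isotopy from $g$ to the identity that consists of rotations near $D$. It lifts, using $(x,y)\mapsto(e^{i\vartheta}x,y)$ near the nodes. So we may also assume that $g$ is the identity. Then $F$ acts trivially on the homology of each smooth fiber.

Near a singular fiber, $F$ is now a family of diffeomorphisms of an annulus fixing its boundary, parametrized by a disc. These are isotopic to the identity, since a nonzero power of the Dehn twist would act nontrivially on fiber homology. We can therefore make $F$ the identity near the singular fibers.

Over the rest of $S$, the map $F$ is a section of a bundle with fiber $\mathrm{Diff}_0(T^2)$. The inclusion of the translations in this group is a homotopy equivalence [EE]. So $F$ deforms, relative to neighborhoods of the singular fibers, to a fiberwise translation. ∎

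## 7. Proofs of the corollaries

*Proof of Corollary B.* The Jacobian of the fibration has Weierstrass data $(a^2A,a^3B)$. Here $(A,B)\in U_k$, and $a$ has $l$ distinct roots outside $D$ [L1]. The $\Gamma$-bundle extends across these roots.

A liftable braid preserves this bundle. By the connectedness of $\mathcal A$, its image in $\mathrm{Mod}(S,D)$ is the monodromy of a loop in $U_k$. The roots of $a$ can be moved arbitrarily in the complement of $D$. By the Birman exact sequence, every preimage of that mapping class is therefore realized by a loop of triples $(A,B,a)$. ∎

*Proof of Corollary C.* The space $U_{2d}$ is a smooth affine variety, so its fundamental group is finitely presented. The group $\pi_1^{\rm orb}(\mathcal M_d)$ is its quotient by the image of the finitely generated group $\pi_1(G_d)$. Theorem A now gives finite presentability.

Lönne [L1, Main Theorem] proved that the algebraic braid monodromy group is generated by the band half-twists $\sigma_{ij}$ with $i\equiv j \pmod 2$ and the cubes $\sigma_{ij}^3$ with $i\not\equiv j\pmod 2$. By [L2, Lemma 3], the stated elements generate the same group. By Corollary B, this group is $\mathrm{Br}(\pi)$.

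For the abelianization, put $k=2d$. Theorem A identifies $\mathrm{Br}(\pi)$ with the quotient of $\pi_1(U_k)$ by the image of $\pi_1(\mathrm{GL}_2/\mu_k)$.

The complement of $U_k$ has two irreducible components. One is the resultant locus $\operatorname{Res}(A,B)=0$. The other is the locus $\delta=0$ of singular Weierstrass surfaces. Hence $H_1(U_k)=\mathbb Z^2$.

At general points of these components, $A^3-B^2$ has the local models $t^3-z^2$ and $t-z^2$. Thus, up to a constant,
$$\operatorname{disc}(A^3-B^2)=\operatorname{Res}(A,B)^3\,\delta .$$
Counting degrees, $\mathrm{GL}_2$ acts on $\operatorname{Res}$ by $\det^{6k^2}$ and on $\delta$ by $\det^{6k(3k-1)}$.

The winding numbers of $\det$ along paths from $1$ to $\mu_k$ form the group $\frac1d\mathbb Z$. So $H_1(\mathrm{Br}(\pi))$ is $\mathbb Z^2$ modulo $12(k,3k-1)$. Since $(k,3k-1)$ is primitive, this is $\mathbb Z\oplus\mathbb Z/12$. ∎

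*Proof of Corollary D.* Let $F$ be such a diffeomorphism. It preserves the fiber class and the orientation of $M$, so it defines an element of $\mathrm{Mod}(\pi)$. By Theorem A, this element is a translation $\tau$ times the monodromy of a loop in $U_4$. Both $F$ and the monodromy fix the section class $\sigma$. Hence $\tau_*\sigma=\sigma$, and $\tau$ is trivial.

So $F$ is isotopic to the monodromy of a loop of K3 surfaces that acts trivially on homology. By Yau's theorem, the ample class $\sigma+3e$ gives a continuous family of Ricci-flat metrics along this loop.

Let $\mathrm{Ein}$ be the space of unit volume Einstein metrics on $M$, and let $\mathrm{TDiff}(M)$ be the group of homologically trivial diffeomorphisms. By the global Torelli theorem, $\mathrm{Ein}\to\mathrm{Ein}/\mathrm{TDiff}(M)$ is a principal bundle with simply connected base [BK]. Our family defines a loop in this base. Its monodromy in $\pi_0\mathrm{TDiff}(M)$ is the class of $F$, which is therefore trivial. ∎

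*Proof of Corollary E.* Collapse the arc to a point $p$. The monodromy around $p$ is conjugate to $\tau\mapsto\tau+2$. Choose a generic equivariant map $f$ with $J_f=z^{-2}$ near $p$ and with simple poles at the other marked points. Its level set is a pattern except for a four-valent vertex at $p$. Property (P1) holds at each of the four corners there.

As long as the level set has a circle, some region is bounded both by a circle and by a component with a marked corner. By (P1), an admissible arc joins these two, and surgery along it removes one circle. Repeat until no circles remain.

Now apply Lemma 5.1 to each region and glue. This gives a rational function $A^3/(A^3-B^2)$ with the prescribed $\Gamma$-bundle, a double pole at $p$, and simple poles elsewhere.

A small perturbation into $U_{2d}$ splits the double pole. The marking extends so that the given arc becomes the short segment between the two new poles. This is a point of $\mathcal A$, and Theorem 2.1 joins it to the point defined by $\pi$. ∎

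## References

- [BK] D. Baraglia and H. Konno, *A note on the Nielsen realization problem for K3 surfaces*, arXiv:1908.03970.
- [De] A. Degtyarev, *Hurwitz equivalence of braid monodromies and extremal elliptic surfaces*, arXiv:0911.0278.
- [Do] S. K. Donaldson, *Polynomials, vanishing cycles and Floer homology*, in Mathematics: Frontiers and Perspectives, AMS, 2000.
- [EE] C. Earle and J. Eells, *A fibre bundle description of Teichmüller theory*, J. Differential Geom. 3 (1969).
- [FL1] B. Farb and E. Looijenga, *The smooth Mordell–Weil group and mapping class groups of elliptic surfaces*, arXiv:2403.15960.
- [FL2] B. Farb and E. Looijenga, *Moduli spaces and period mappings of genus one fibered K3 surfaces*, preprint.
- [Gr] A. Gramain, *Le type d'homotopie du groupe des difféomorphismes d'une surface compacte*, Ann. Sci. École Norm. Sup. 6 (1973).
- [Ha] A. Hattori, *Topology of $\mathbb C^n$ minus a finite number of affine hyperplanes in general position*, J. Fac. Sci. Univ. Tokyo 22 (1975).
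- [HT] A. Hatcher and W. Thurston, *A presentation for the mapping class group of a closed orientable surface*, Topology 19 (1980).
- [J1] F. Jackson, *How large is the braid monodromy of low-genus Lefschetz fibrations?*, arXiv:2510.04389.
- [J2] F. Jackson, *Universal braids for elliptic fibrations*, arXiv:2608.19138.
- [KMMW] S. Kamada, Y. Matsumoto, T. Matumoto and K. Waki, *Chart description and a new proof of the classification theorem of genus one Lefschetz fibrations*, J. Math. Soc. Japan 57 (2005).
- [L1] M. Lönne, *On bifurcation braid monodromy of elliptic fibrations*, Topology 45 (2006); arXiv:math/0410295.
- [L2] M. Lönne, *Hurwitz stabilisers of some short redundant Artin systems for the braid group $\mathrm{Br}_3$*, arXiv:math/0406154.
- [Moi] B. Moishezon, *Complex Surfaces and Connected Sums of Complex Projective Planes*, with an appendix by R. Livné, Lecture Notes in Math. 603, 1977.
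- [Mo1] M. Morariu, *The smooth narrow Mordell–Weil group of elliptically fibered 4-manifolds*, arXiv:2608.24673.
- [Mo2] M. Morariu, *A smooth Shioda–Tate isomorphism for elliptically fibered 4-manifolds*, arXiv:2611.05177.
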